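\documentclass[11pt,a4paper,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tEE}{\widetilde{\mathbb{E}}}
\newcommand{\Var}{\mathbb{V}\mathrm{ar}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
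\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\sd}{\mathsf{s}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\tf}{\mathtt{F}}

\title[Exact rates for Stochastic Heat Flow and 2D Directed Polymers]{Exact Extinction Rates and Sharp Thresholds for\\ Stochastic Heat Flow and 2D Directed Polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exact exponential rate of local extinction of the critical 2D Stochastic Heat Flow (SHF), for initial conditions on every exponential scale, in terms of one universal convex function. The two spatial transitions found by Berger, Caravenna and Turchi are shown to be sharp, as they conjectured, and to occur on different scales. The passage from extinction to averaging has a Gaussian profile: spatial averages converge to $1/2$ on the critical scale, and no scale produces a random limit.

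The corresponding results hold for 2D directed polymers with general disorder, uniformly in the supercritical regime. We also prove that the polymer free energy is asymptotic to a universal constant times $\e^{-\pi/\sigma^2(\beta)}$, and we express the constant through the free energy of the SHF.
\end{abstract}

\maketitle

\section{Introduction and main results on the Stochastic Heat Flow}

Two-dimensional directed polymers in their critical window converge to the critical 2D \emph{Stochastic Heat Flow} (SHF) of Caravenna, Sun and Zygouras \cite{CSZ23}. We study its one-time marginal $\sZ_t^\vt(\dd x)$, a random measure on $\R^2$ with disorder parameter $\vt\in\R$. We normalize it as in \cite{BCT}, so that its mean is the Lebesgue measure.

For a probability density $\varphi$ write $\sZ_t^\vt(\varphi)=\int\varphi\,\dd\sZ_t^\vt$ and $\varphi_R(x)=R^{-2}\varphi(x/R)$. By scaling covariance \cite[Theorem 1.2]{CSZ23}, the law of $\sZ_t^\vt(\varphi_{\sqrt t})$ depends on $(t,\vt)$ only through
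\[
\tau\coloneqq t\,\e^{\vt}.
\]
Large time and strong disorder thus form a single regime, $\tau\to\infty$.

\subsection{Overview of the results}

Let $\cM_1(R)$ be the set of densities supported in the ball $B(0,R)$, and let $\cU_R$ be the uniform one. The main theorem of Berger, Caravenna and Turchi \cite[Theorem 1.1]{BCT} states that, for some universal positive constants,
\begin{equation}\label{eq:BCT}
c_1^{-1}\e^{-c_1\tau}\le\sup_{\varphi\in\cM_1(\e^{c_0\tau}\sqrt t)}\EE\bigl[\sZ_t^\vt(\varphi)\wedge1\bigr]\le c_2^{-1}\e^{-c_2\tau},
\end{equation}
with similar bounds for tail probabilities and fractional moments. They deduce two transitions on scales $\e^{c\tau}\sqrt t$. As $c$ grows, the mass of a ball passes from $0$ to $\infty$, and spatial averages pass from $0$ to $1$. They conjecture that both transitions are sharp, and ask whether a random limit appears at the second threshold \cite[Conjectures 1.6, 1.8 and Remark 1.9]{BCT}.

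We find the exact rate in \eqref{eq:BCT} for every $c_0$ (Theorem \ref{th:rate}), prove both conjectures, and answer the question in the negative (Theorems \ref{th:mass} and \ref{th:average}). Section \ref{sec:polymers} gives the analogues for polymers and for the discretized stochastic heat equation, together with the exact asymptotics of the free energy.

Three points are left open. Our constants are limits for which we have bounds but no closed formula. We do not describe the mass of a ball exactly at the first threshold. Moments of order $p>2$ are not treated.

\subsection{Related literature}

After the bounds of \cite{Lac10,BL17,BCT}, Berger and Nakajima \cite{BN26} proved that the polymer free energy is of order $-\e^{-\pi/\sigma^2(\beta)}$. They estimated the Lyapunov exponents of order $p\in(0,2]$ up to multiplicative constants, and conjectured that exact constants exist. Uniform upper bounds on fractional moments of the SHF are proved in \cite{BTZ26}. Liu and Xie \cite{LX26} applied the Gaussian convexity theorem of Chen \cite{Chen} to compare moments of the SHF and of Gaussian polymers, and raised the problem of non-Gaussian disorder.

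The shape of our results is familiar from the random energy model and from sums of independent random exponentials \cite{BKL02,BBM05}, where the limit $1/2$ also appears. Similar transitions are known for parabolic Anderson models \cite{BMR05,CM07}. The task here is to prove the required large deviation and central limit theorems for the partition function, uniformly as $\beta\downarrow0$. Among our tools, the erasure of disorder in a time slab also appears in \cite{KPZ26}, logarithmic energies are used in \cite{BN26}, and our change of initial condition refines the change of scale of \cite{BCT}.

\subsection{Main results for the SHF}

All limits in this subsection are taken as $\tau\to\infty$.

\subsubsection{Lyapunov exponents and local extinction}

\begin{theorem}[Lyapunov exponents]\label{th:lyap}
There is a continuous convex function $\Lambda\colon[0,2)\to\R$, with $\Lambda(0)=\Lambda(1)=0$ and $\Lambda<0$ on $(0,1)$, such that for every $p\in(0,2)$
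\[
\log\EE\bigl[\sZ_t^\vt(\cU_{\sqrt t})^p\bigr]=\tau\Lambda(p)+O(\log\tau).
\]
The constants $\ff\coloneqq-\Lambda'(0+)$ and $\hh\coloneqq\Lambda'(1-)$ are positive and finite, and $\tau^{-1}\log\sZ_t^\vt(\cU_{\sqrt t})\to-\ff$ in $L^1$.
\end{theorem}

The next results are expressed through $\Lambda$. Define
\begin{equation}\label{eq:Psi}
\Psi(a)\coloneqq\min_{0\le p\le1}\{\Lambda(p)+(1-p)a\},\qquad
\mm(c)\coloneqq\inf_{0<p\le1}\frac{\Lambda(p)+2c}{p},
\end{equation}
and
\[
\tilde c\coloneqq-\tfrac12\min_{0\le p\le1}\Lambda(p),\qquad \hat c\coloneqq\tfrac12\hh .
\]
The function $\Psi$ is concave, negative on $(-\infty,\hh)$ and zero on $[\hh,\infty)$. In particular it is strictly increasing on $(-\infty,\hh]$.

\begin{theorem}[Exact extinction rates]\label{th:rate}
Fix $c\ge0$ and $\eps,\gamma\in(0,1)$. With suprema over $\varphi\in\cM_1(\e^{c\tau}\sqrt t)$,
\begin{align}
\frac1\tau\log\sup_\varphi\EE\bigl[\sZ_t^\vt(\varphi)\wedge1\bigr]&\longrightarrow\Psi(2c),\label{eq:rate1}\\
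\frac1\tau\log\sup_\varphi\PP\bigl(\sZ_t^\vt(\varphi)\ge\eps\bigr)&\longrightarrow\Psi(2c),\label{eq:rate2}\\
\frac1\tau\log\sup_\varphi\EE\bigl[\sZ_t^\vt(\varphi)^\gamma\bigr]&\longrightarrow\min_{\gamma\le p\le1}\frac\gamma p\bigl(\Lambda(p)+2c(1-p)\bigr).\label{eq:rate3}
\end{align}
\end{theorem}

Thus exponential decay holds in \eqref{eq:BCT} exactly when $c_0<\hat c$, and its rate is $-\Psi(2c_0)$.

\subsubsection{The two transitions on large spatial scales}

\begin{theorem}[Mass of large balls]\label{th:mass}
For every $c>0$,
\[
\frac1\tau\log\frac{\sZ_t^\vt\bigl(B(0,\e^{c\tau}\sqrt t)\bigr)}{t}\longrightarrow\mm(c)\qquad\text{in probability}.
\]
Hence, as $t\to\infty$ with $\vt$ fixed or $\vt\to\infty$ with $t$ fixed, the mass of this ball tends in probability to $0$ if $c<\tilde c$ and to $\infty$ if $c>\tilde c$.
\end{theorem}

Let $\Phi$ be the standard normal distribution function.

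\begin{theorem}[From extinction to averaging]\label{th:average}
There is $\sd\in(0,\infty)$ such that, for every density $\varphi$ and every choice of $r=r(t,\vt)\ge1$,
\[
\sZ_t^\vt(\varphi_{r\sqrt t})-\Phi\Bigl(\frac{2\log r-\hh\tau}{\sd\sqrt\tau}\Bigr)\longrightarrow0\qquad\text{in probability}.
\]
In particular, for $r=\e^{c\tau}$ the limit of $\sZ_t^\vt(\varphi_{r\sqrt t})$ is $0$ if $c<\hat c$, is $\frac12$ if $c=\hat c$, and is $1$ if $c>\hat c$.
\end{theorem}

The two thresholds are distinct. Below, $\gamma_{\rm E}$ is Euler's constant.

\begin{proposition}[Bounds on the constants]\label{pr:constants}
We have $\ff\le\hh\le\frac12\e^{-\gamma_{\rm E}}$ and $\frac18\ff\le\tilde c\le\frac14\hat c$.
\end{proposition}

\subsection{Structure of the paper}

Section \ref{sec:polymers} states the results for polymers. Section \ref{sec:strategy} explains the strategy and states three propositions, which are proved in Sections \ref{sec:factor}, \ref{sec:comparison} and \ref{sec:asymptotics}. The main results are deduced in Section \ref{sec:main}.

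\subsection{Notation}

We write $x\wedge y=\min(x,y)$ and $x^\pm=\max(\pm x,0)$. A mass function is a probability on $\Z^2$. For functions on $\Z^2$, $|\cdot|_p$ is the $\ell^p$ norm and $*$ is convolution. For random variables, $\|\cdot\|_p$ is the $L^p$ norm.

\section{Main results for 2D directed polymers and stochastic heat equation}\label{sec:polymers}

\subsection{Strong disorder for 2D directed polymers}

Let $S$ be the simple random walk on $\Z^2$, with law $\mathbf P_f$ when $S_0$ has law $f$. Let $q_n$ be its $n$-step kernel and $u(n)=q_{2n}(0)$. The disorder $(\omega(n,x))$ is i.i.d.\ under $\PP$, with mean $0$, variance $1$ and $\lambda(\beta)\coloneqq\log\EE[\e^{\beta\omega}]<\infty$ for $|\beta|<2$. For $\beta\in(0,1)$ put $w=\e^{\beta\omega-\lambda(\beta)}$, $\sigma^2=\sigma^2(\beta)=\Var[w]$ and
\[
Z_N(f)\coloneqq\mathbf E_f\Bigl[\prod_{k=1}^Nw(k,S_k)\Bigr],\qquad Z_N\coloneqq Z_N(\delta_0).
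\]
The natural unit of time is
\[
\ell=\ell_\beta\coloneqq\e^{\pi/\sigma^2(\beta)-\alpha},\qquad\alpha\coloneqq4\log2+\gamma_{\rm E}-\pi,
\]
and we set $L\coloneqq\lceil\ell\rceil$. For polymers, $\tau$ denotes $N/\ell$. Since $\pi\sum_{k\le N}u(k)=\log N+\alpha+O(1/N)$, the parameter $\vt(N,\beta)=\pi\sum_{k\le N}u(k)-\pi/\sigma^2$ of \cite{BCT} satisfies $\e^{\vt(N,\beta)}=\tau+O(1)$.

Our proofs rely on two results from the literature. The first is the convergence to the SHF \cite{CSZ23}. Given a density $\varphi$, let $\varphi^{(L)}$ be the mass function which gives each even site $x$ the mass of $\varphi$ on $\{y\colon|\sqrt L\,y-x|_1\le1\}$. Then, for fixed $\tau>0$,
\begin{equation}\label{eq:CSZ}
Z_{\lfloor\tau L\rfloor}(\varphi^{(L)})\longrightarrow\sZ_\tau^0(\varphi)\qquad\text{in law as }\beta\downarrow0 .
\end{equation}
The second is a special case of \cite[Theorem 2.2]{BCT}: for some $c_2>0$, all $N$ and all $\beta\in(0,1)$,
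\begin{equation}\label{eq:input}
\EE[Z_N\wedge1]\le c_2^{-1}\exp\bigl(-c_2\,\e^{\vt(N,\beta)}\bigr).
\end{equation}

Define the rescaled Lyapunov exponents
\[
\Lambda_\beta(p)\coloneqq\ell_\beta\lim_{N\to\infty}\frac1N\log\EE[Z_N^p]\quad(0\le p<2),\qquad\hh_\beta\coloneqq\Lambda_\beta'(1-),
\]
and define $\Psi_\beta,\mm_\beta$ from $\Lambda_\beta$ as in \eqref{eq:Psi}. A mass function $f$ is \emph{$A$-spread on scale $R$} if $f\le AR^{-2}$ and $f$ is supported in $B(0,AR)$.

\begin{theorem}[Exact asymptotics for polymers]\label{th:polymer}
There are constants $\sd_\beta\in(0,\infty)$ with the following property. Fix $\bar\beta<1$ and $A\ge1$. Let $N$, $\beta\in(0,\bar\beta]$, $r\ge1$ and $f$ vary in any way such that $\tau=N/\ell_\beta\to\infty$ and $f$ is $A$-spread on scale $r\sqrt N$.
\begin{enumerate}
\item[(i)] If $\tau^{-1}\log r\to c\in[0,\infty)$, then for every $b\in\R$
\[
\log\EE\bigl[Z_N(f)\wedge\e^{b\tau}\bigr]=\tau\min\{b,\Psi_\beta(2c+b)\}+o(\tau).
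\]
The upper bound holds for all mass functions supported in $B(0,Ar\sqrt N)$.
\item[(ii)] If $\tau^{-1}\log r\to c\in(0,\infty)$, then $\tau^{-1}\log(r^2Z_N(f))-\mm_\beta(c)\to0$ in probability.
\item[(iii)] For any $r$, we have $Z_N(f)-\Phi\Bigl(\dfrac{2\log r-\hh_\beta\tau}{\sd_\beta\sqrt\tau}\Bigr)\to0$ in probability.
\end{enumerate}
\end{theorem}

\subsection{Universality and free energy}

The free energy is $\tf(\beta)=\lim_NN^{-1}\EE[\log Z_N]$; see \cite[Theorem 2.1]{Com17}.

\begin{theorem}[Universal constants]\label{th:universal}
For every law of the disorder as above, as $\beta\downarrow0$,
\[
\Lambda_\beta(p)\to\Lambda(p)\quad(0\le p<2),\qquad\hh_\beta\to\hh,\qquad\sd_\beta\to\sd,
\]
and
\[
\tf(\beta)\sim-\ff\,\e^{\alpha}\,\e^{-\pi/\sigma^2(\beta)} .
\]
\end{theorem}

This proves Conjecture 1 of \cite{BN26}, and their Conjecture 2 for $p<2$. The case $p=2$ is \cite[Theorem 1.3]{BN26}.

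\subsection{The supercritical stochastic heat equation}

Let $u^\beta(N,x)$ solve the discretized stochastic heat equation with flat initial datum, as in \cite[Section 2.2]{BCT}. As a field in $x\in\R^2$ it has the law of $Z_N(\delta_{[x]})$, where $[x]$ is a nearest site of the appropriate parity.

\begin{corollary}\label{co:SHE}
For a density $\varphi$, let $I_N=\int\varphi(x)\,u^\beta\bigl(N,\exp(c\,\e^{\vt(N,\beta)})\sqrt N\,x\bigr)\,\dd x$.
\begin{enumerate}
\item[(i)] If $\beta\downarrow0$ and $\vt(N,\beta)\to\infty$, then $I_N$ tends in probability to $0$ for $0\le c<\hat c$ and to $1$ for $c>\hat c$.
\item[(ii)] If $\beta\in(0,1)$ is fixed, then $I_N$ tends in probability to $0$, $\frac12$ or $1$ according as $c\ge0$ is smaller than, equal to or larger than $\hh_\beta/2$.
\end{enumerate}
\end{corollary}

\begin{remark}
This proves the sharpness predicted in \cite[Conjecture 2.4]{BCT}. That conjecture asks for one threshold covering both (i) and (ii), which is impossible in general. Indeed, subadditivity of $x\mapsto x^p$ gives $\Lambda_\beta(p)\le\ell_\beta\{(1-p)\log4+\lambda(p\beta)-p\lambda(\beta)\}$ for $p\le1$, with equality at $p=1$. Hence $\hh_\beta\ge\ell_\beta\{\beta\lambda'(\beta)-\lambda(\beta)-\log4\}$. Let $\omega$ equal $M$ with probability $\e^{-M/2}$ and lie in $[-2,2]$ otherwise. At $\beta=3/4$ we have $\beta\lambda'-\lambda=M/2+o(1)$, so $\hh_{3/4}>\hh$ for large $M$.
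\end{remark}

\section{Strategy of the proof}\label{sec:strategy}

From now on $\beta\in(0,\bar\beta]$ with $\bar\beta<1$ fixed. The letter $C\ge1$ denotes constants that depend only on $\bar\beta$, on the law of $\omega$, and on any parameter shown as a subscript. They never depend on $\beta$. Note that $\ell\le L\le3\ell$.

Partition $\Z^2$ into translates of $\{0,\dots,\lceil\sqrt L\rceil-1\}^2$, called \emph{cells}. A cell has between $L$ and $4L$ sites and diameter at most $2\sqrt L$. Let $\upsilon$ be uniform on the cell of the origin, and put
\[
W_n\coloneqq Z_{n-L}(\upsilon),\qquad t_n\coloneqq n/\ell\qquad(n\ge L).
\]

We describe a random variable $X\ge0$ by its \emph{truncated mean} $T_X(K)\coloneqq\EE[X\wedge K]$. This is concave and nondecreasing in $K$, with $T_X(0)=0$, so $T_X(MK)\le MT_X(K)$ for $M\ge1$. For $p\in(0,1)$,
\begin{equation}\label{eq:mellin}
\EE[X^p]=p(1-p)\int_0^\infty T_X(K)K^{p-2}\,\dd K .
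\end{equation}
Since $T_X(K)\le K$, it follows that
\begin{equation}\label{eq:transfer}
T_X(K)\le A\,T_Y(MK)+\eps\ \ \text{for all }K\quad\Longrightarrow\quad\EE[X^p]\le AM^{1-p}\EE[Y^p]+\eps^p .
\end{equation}
If $X>0$ has mean one, let $\widetilde X$ have the size-biased law $x\,\PP(X\in\dd x)$. With $\mathbf e$ an independent standard exponential variable,
\begin{equation}\label{eq:cdf}
T_X(\e^x)=\PP(\log\widetilde X-\mathbf e\le x).
\end{equation}

\subsection*{Step 1: approximate factorization}

The main estimate says that $W_{n+m}$ behaves like a product of independent factors, up to a polynomial change of level.

\begin{proposition}[Factorization]\label{pr:factor}
Let $n,m\ge L$ and $t=t_{n+m}$. Let $W_m'$ be a copy of $W_m$ independent of $W_n$. For all $K>0$,
\[
(1-t^{-2})\,T_{W_nW_m'}(t^{-C}K)-C\e^{-t^2}\le T_{W_{n+m}}(K)\le T_{W_nW_m'}(t^CK)+C\e^{-t^2}.
\]
Moreover $\bigl|\log\|W_{n+m}\|_p-\log\|W_n\|_p-\log\|W_m\|_p\bigr|\le C_p\log t$ for $p\in(1,2)$.
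\end{proposition}

\subsection*{Step 2: two comparison inequalities}

Factorization controls each fixed moment. To reach the free energy we must let $p\downarrow0$ uniformly in $\beta$. For the central limit theorem we need a nondegenerate variance.

\begin{proposition}[Comparison]\label{pr:comparison}
There are constants $C_1$ and $p_0\in(0,\frac1{2C_1}]$, with $C_1\ge1$, such that for every $N$ and every finitely supported mass function $f$, the variable $Z=Z_N(f)$ satisfies
\begin{gather}
\frac1p\log\EE[Z^p]\le(1-C_1p)\,\EE[\log Z]\qquad(0<p\le p_0),\label{eq:comp1}\\
\Var[\log\widetilde Z]\ge C^{-1}\,\EE[\log\widetilde Z].\label{eq:comp2}
\end{gather}
\end{proposition}

For Gaussian disorder, both bounds follow from Chen's convexity theorem \cite{Chen,LX26}, which suggested them. Our proofs work for general disorder.

\subsection*{Step 3: asymptotics on one cell}

Steps 1 and 2 yield the following.

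\begin{proposition}\label{pr:asymptotics}
The functions $\Lambda_\beta$ are convex and $C$-Lipschitz on $[0,1]$, and $\Lambda_\beta(\frac12)\le-C^{-1}$. There are constants $\sd_\beta$ such that $\hh_\beta,\sd_\beta\in[C^{-1},C]$ and the following hold with $t=t_n$.
\begin{enumerate}
\item[(a)] $|\log\EE[W_n^p]-t\Lambda_\beta(p)|\le C_p\log(2t)$ for $p\in(0,2)$.
\item[(b)] $|\Lambda_\beta(p)/p-\ell\,\tf(\beta)|\le Cp$ and $|\Lambda_\beta(1-p)/p+\hh_\beta|\le Cp^{1/3}$ for $0<p\le p_0$.
\item[(c)] As $t\to\infty$, $T_{W_n}(\e^x)-\Phi\bigl(\frac{x-\hh_\beta t}{\sd_\beta\sqrt t}\bigr)\to0$, uniformly in $\beta$ and $x$.
\item[(d)] As $t\to\infty$, $t^{-1}\log T_{W_n}(\e^{at})-\Psi_\beta(a)\to0$, uniformly in $\beta$ and in bounded $a$.
\end{enumerate}
\end{proposition}

An initial condition spread over $\cN$ cells gives an average of $\cN$ almost independent copies of $W_n$. Such an average is governed by $T_{W_n}(\cN)$, which leads to Theorem \ref{th:polymer}. Uniformity in $\beta$ then lets us exchange the limits $\tau\to\infty$ and $\beta\downarrow0$.

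\section{Proof of the factorization}\label{sec:factor}

We use the standard bounds $q_k(x)\le C/k$, $u(k)\le1/(\pi k)$ and $\mathbf P(\max_{k\le n}|S_k-S_0|\ge y)\le C\e^{-y^2/(Cn)}$.

\subsection{Second moment estimates}

Let $Q(k,x)=q_k(x)^2\one_{\{k\ge1\}}$ and $\sU=\sum_{j\ge0}\sigma^{2(j+1)}Q^{*j}$, with convolution in space and time. For $a,b\colon\Z^2\to[0,\infty)$ let
\[
Y_n(a,b)=\sum_xa(x)\,\mathbf E_{\delta_x}\Bigl[\prod_{k=1}^nw(k,S_k)\,b(S_n)\Bigr].
\]
Expand the product in the orthogonal monomials in $w-1$, and decompose according to the first and last points of each monomial. This gives
\begin{equation}\label{eq:chaos}
\Var[Y_n(a,b)]=\sum_{1\le i\le j\le n}\sum_{x,y}(a*q_i)(x)^2\,\sU(j-i,y-x)\,(b*q_{n-j})(y)^2 .
\end{equation}

\begin{lemma}\label{le:U}
We have $\sum_{k\le n}\sum_x\sU(k,x)\le C\e^{Cn/L}$, and $\sU(k,x)\le C/k^2$ for $1\le k\le L$.
\end{lemma}

\begin{proof}
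For $\kappa\le1$ we have $\hat u(\kappa)\coloneqq\sum_{k\ge1}\e^{-\kappa k}u(k)\le\frac1\pi\log(2/\kappa)$. Take $\kappa=C_0/L$ with $C_0$ a large constant. If $L\ge C_0$, then $\hat u(\kappa)\le\sigma^{-2}-1$, so
\[
\sum_{k,x}\e^{-\kappa k}\sU(k,x)=(\sigma^{-2}-\hat u(\kappa))^{-1}\le1.
\]
If $L<C_0$, the sum to be bounded equals $\sigma^2\EE[Z_n^2]\le\sigma^2(1+\sigma^2)^n$. The first claim follows in both cases.

The map $\partial F(k,x)=kF(k,x)$ is a derivation for convolution. Hence $\partial\sU=\sU^{*2}*\partial Q$ and
\[
\partial^2\sU=\sU^{*2}*\partial^2Q+2\,\sU^{*3}*(\partial Q)^{*2}.
\]
Now $\partial^2Q\le C$. Also $\partial Q(k,x)\le Cq_k(x)$, so $(\partial Q)^{*2}(k,x)\le Ckq_k(x)\le C$. The mass of $\sU$ up to time $L$ is bounded, so $\partial^2\sU\le C$ up to that time.
\end{proof}

Taking $b=1$ in \eqref{eq:chaos}, we get for every mass function $f\le A/L$
\begin{equation}\label{eq:second}
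\EE[Z_N(f)^2]\le1+CA\,\e^{CN/L},\qquad\text{and in particular}\qquad\EE[W_n^2]\le\e^{Ct_n}.
\end{equation}

\begin{lemma}\label{le:slab}
Let $\cA(a)=|a|_1^2+\sum_{i=1}^L|a*q_i|_2^2$. Then $\EE[Y_L(a,b)^2]\le CL^{-2}\cA(a)\cA(b)$.
\end{lemma}

\begin{proof}
The mean is at most $C|a|_1|b|_1/L$. In \eqref{eq:chaos} with $n=L$, one of $i$, $j-i$, $L-j$ is at least $L/3$. If $i\ge L/3$, bound $a*q_i\le C|a|_1/L$ and sum $\sU$ over $(i,x)$. What remains is $\sum_j|b*q_{L-j}|_2^2\le\cA(b)$. The case $L-j\ge L/3$ is symmetric. If $j-i\ge L/3$, use $\sU\le C/L^2$.
\end{proof}

\subsection{Changing the initial condition}

Let $\chi$ be the mass function proportional to $\e^{-|x|/\sqrt L}$. Its normalizing constant is of order $L$.

\begin{lemma}\label{le:initial}
Let $t\ge2$ and $\rho,A\ge1$. Let $f$ be any mass function, and let $g\le A/L$ be a mass function supported in one cell. For all $N\ge0$ and $K>0$,
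\[
T_{Z_N(f)}(K)\le T_{Z_N(g)}(CA\rho^2t^4K)+f\bigl(\{|x|>\rho\sqrt L\}\bigr)+C\e^{-t^2}.
\]
\end{lemma}

\begin{proof}
Suppose that $X=\sum_z\nu(z)X_z$, where $\nu$ is a mass function and each $X_z$ has the law of a mean-one variable $Y$. By concavity, $T_Y\le T_X$. Suppose also that $X\ge\kappa(z)X_z$, with $\kappa>0$ deterministic on the support of $\nu$. Then
\[
X\wedge K=\sum_z\nu(z)X_z\bigl(1\wedge K/X\bigr)\le\sum_z\nu(z)\bigl(X_z\wedge K/\kappa(z)\bigr).
\]
Concavity of $T_Y$ gives, for every set $D$,
\begin{equation}\label{eq:mixture}
T_X(K)\le T_Y\Bigl(K\sum_{z\in D}\frac{\nu(z)}{\kappa(z)}\Bigr)+\nu(D^c).
\end{equation}

The variable $Z_N(f*\chi)$ is a mixture of translates of $Z_N(f)$. It is also a mixture of translates of $Z_N(\chi)$ with weights $\nu=f$. If $B_z$ is the cell of $z$, then $f*\chi\ge\e^{-2}f(B_z)\chi(\cdot-z)$. Take $\kappa(z)=\e^{-2}f(B_z)$ and $D=B(0,\rho\sqrt L)$, which meets at most $C\rho^2$ cells. Then
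\[
T_{Z_N(f)}(K)\le T_{Z_N(f*\chi)}(K)\le T_{Z_N(\chi)}(C\rho^2K)+f(D^c).
\]

By translation invariance we may assume that $g$ is supported in the cell of the origin. Then $g*\chi\ge\e^{-2}\chi$ and $g(\cdot-z)\le CA\e^{|z|/\sqrt L}\chi$. Apply \eqref{eq:mixture} with $\nu=\chi$, $\kappa(z)=\e^{-|z|/\sqrt L}/(CA)$ and $D=B(0,2t^2\sqrt L)$. Since $\nu/\kappa\le CA/L$,
\[
T_{Z_N(\chi)}(K)\le T_{Z_N(g*\chi)}(K)\le T_{Z_N(g)}(CAt^4K)+C\e^{-t^2}.\qedhere
\]
\end{proof}

For $p\ge1$ there are simpler bounds. If $0\le f\le A/L$ is supported in $k$ cells and $g$ is any mass function, then
\begin{equation}\label{eq:Lp}
\|Z_N(f)\|_p\le4Ak\,\|Z_N(\upsilon)\|_p,\qquad\|Z_N(g)\|_p\ge C^{-1}\max_Bg(B)\,\|Z_N(\upsilon)\|_p ,
\end{equation}
where $B$ runs over cells. The first bound is Minkowski's inequality. For the second, Minkowski gives $\|Z_N(g)\|_p\ge\|Z_N(g*\chi)\|_p$, and $g*\chi\ge g(B)/(CL)$ on $B$.

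\subsection{Erasing the disorder in a slab}

Fix $n,m\ge L$, so that $t=t_{n+m}\ge2$. Constant factors can thus be absorbed in powers of $t$. Split the time range of $W_{n+m}$ into $[1,n-L]$, the \emph{slab} $(n-L,n]$, and $(n,n+m-L]$. Let $\cG$ be the $\sigma$-field of the disorder outside the slab.

Let $a(x)$ be the contribution to $W_n$ of the paths ending at $x$, so that $|a|_1=W_n$. Let $b(y)$ be the point-to-plane partition function from $(n,y)$ over the last time interval, and write $b[f]=\sum_yf(y)b(y)$. Then $a$ and $b$ are independent, and $b[f]$ has the law of $Z_{m-L}(f)$. Set
\[
g=(a*q_L)/W_n,\qquad D=B(0,t^2\sqrt L)\cap\Z^2 .
\]
The random mass function $g$ depends only on $a$, and
\begin{equation}\label{eq:g}
g\le C/L,\qquad\EE[W_{n+m}\,|\,\cG]=W_n\,b[g],\qquad\EE[W_n\,g(D^c)]=\mathbf P_\upsilon(S_n\notin D)\le C\e^{-t^2}.
\end{equation}
For $E\subset\Z^2$, let $Y_E$ be the contribution to $W_{n+m}$ of the paths with $S_n\in E$.

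\begin{lemma}\label{le:conditional}
There is a $\cG$-measurable $\cR\ge0$ with $\EE[\cR]\le\e^{-3t^2}$ such that, for every $\cG$-measurable set $E\subset D$,
\[
\EE[Y_E^2\,|\,\cG]\le Ct^4\bigl(W_n\,b[\one_E]/L\bigr)^2+\cR .
\]
\end{lemma}

\begin{proof}
For $\delta\in(0,1)$ and $v\ge0$ let $\cA_\delta(v)=\sum_{1\le i\le\delta L}|v*q_i|_2^2$. Since $|v*q_i|_2^2\le u(i)|v|_1^2$,
\begin{equation}\label{eq:energy}
\cA(v)\le C\log(\e/\delta)\,|v|_1^2+\cA_\delta(v).
\end{equation}
Let $1\le i\le L$. Apply \eqref{eq:chaos} with terminal function $q_i(z-\cdot)$ and sum over $z$. By Lemma \ref{le:U} and $|\upsilon*q_k|_2^2\le1/L$,
\[
\EE\bigl[|a*q_i|_2^2\bigr]\le\frac1L\Bigl(1+\e^{Ct}\sum_{k=0}^nu(k+i)\Bigr)\le\frac{\e^{Ct}}L\sqrt{L/i}.
\]
The polarized form of \eqref{eq:chaos} gives $\EE[b(y)b(y')]\le1+\e^{Ct}\sum_{k=1}^mq_{2k}(y-y')$. Therefore $\EE[|b\one_D|_1^2]\le\e^{Ct}L^2$ and
\[
\EE\bigl[|(b\one_D)*q_i|_2^2\bigr]\le|D|\Bigl(1+\e^{Ct}\sum_{k=1}^mu(k+i)\Bigr)\le\e^{Ct}L\sqrt{L/i}.
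\]
Summing over $i\le\delta L$ gives $\EE[\cA_\delta(a)]\le\e^{Ct}\sqrt\delta$ and $\EE[\cA_\delta(b\one_D)]\le\e^{Ct}L^2\sqrt\delta$.

Take $\delta=\e^{-C_0t^2}$. Lemma \ref{le:slab}, applied to $a$ and $b\one_E\le b\one_D$, and \eqref{eq:energy} give the stated bound with
\[
\cR=CL^{-2}\bigl\{C_0t^2W_n^2\,\cA_\delta(b\one_D)+C_0t^2\cA_\delta(a)\,|b\one_D|_1^2+\cA_\delta(a)\cA_\delta(b\one_D)\bigr\}.
\]
By independence $\EE[\cR]\le C_0\e^{Ct}\sqrt\delta$. This is at most $\e^{-3t^2}$ once the constant $C_0$ is large enough.
\end{proof}

\subsection{Proof of Proposition \ref{pr:factor}}

\emph{Upper bound.} By Jensen's inequality and \eqref{eq:g},
\[
T_{W_{n+m}}(K)\le\EE[W_nb[g]\wedge K]=\EE\bigl[W_n\,\EE[b[g]\wedge(K/W_n)\,|\,a]\bigr].
\]
Given $a$, Lemma \ref{le:initial} with $\rho=t^2$ compares $b[g]$ with $b[\upsilon]$, which we take as $W_m'$. The additive errors have total expectation at most $C\e^{-t^2}$ by \eqref{eq:g}.

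\smallskip
\emph{Lower bound.} The claim is trivial for $K\le\e^{-t^2}$, so let $K>\e^{-t^2}$. Let $\cN\le Ct^4$ be the number of cells meeting $D$, and let $\eta$ be a negative power of $t$. For a cell $B$ put
\[
E_B=\{y\in B\cap D\colon g(y)\ge\eta/L\},
\]
and call $B$ \emph{good} if $g(E_B)\ge\eta$. We choose the power in $\eta$ so that
\begin{equation}\label{eq:good}
\sum_{B\text{ good}}g(E_B)\ge1-g(D^c)-\eta|D|/L-\eta\cN\ge1-g(D^c)-\tfrac12t^{-2}.
\end{equation}

For good $B$ let $g_B$ be $g$ conditioned on $E_B$, so that $g_B\le C/(\eta L)$. Put
\[
G_B\coloneqq\EE[Y_{E_B}\,|\,\cG]=g(E_B)\,W_n\,b[g_B]\ge\eta\,W_n\,b[\one_{E_B}]/L .
\]
Lemma \ref{le:conditional} gives $\EE[Y_{E_B}^2\,|\,\cG]\le MG_B^2+\cR$ with $M=t^C$. Set $K'=K/\cN$, $K''=K'/(2t^2M)$ and $\kappa=1\wedge(K''/G_B)$. Since $y\wedge K'\ge\kappa y-\kappa^2y^2/K'$ for $y\ge0$,
\[
\EE[Y_{E_B}\wedge K'\,|\,\cG]\ge(1-\tfrac12t^{-2})(G_B\wedge K'')-\cR/K' .
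\]
Next, $G_B\wedge K''\ge g(E_B)\,(W_nb[g_B]\wedge K'')$. Given $a$, Lemma \ref{le:initial} for the pair $(\upsilon,g_B)$ with $\rho=2$ yields
\[
\EE[G_B\wedge K''\,|\,a]\ge g(E_B)\Bigl(\EE[W_nW_m'\wedge t^{-C}K\,|\,a]-CW_n\e^{-t^2}\Bigr).
\]
Finally $W_{n+m}\wedge K\ge\sum_{B\text{ good}}Y_{E_B}\wedge K'$. Sum over $B$, use \eqref{eq:good} and take expectations. The term $g(D^c)$ costs at most $\EE[W_ng(D^c)]\le C\e^{-t^2}$. The remainder costs at most $\cN^2\EE[\cR]/K\le C\e^{-t^2}$. This proves the lower bound.

\smallskip
\emph{Moments of order $p\in(1,2)$.} The variables $Y_{D^c}$ and $W_ng(D^c)$ have $L^1$ norm at most $C\e^{-t^2}$ and $L^2$ norm at most $\e^{Ct}$. By interpolation their $L^p$ norms are at most $\frac12$ for $t\ge C_p$. For smaller $t$ the claim follows from \eqref{eq:second}. Lemma \ref{le:conditional}, conditional Jensen and \eqref{eq:Lp} give
\[
\|Y_D\|_p\le t^C\|W_n\|_p\|W_m\|_p+1 .
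\]
In the other direction, $\max_Bg(B)\ge(1-g(D^c))/\cN$. So \eqref{eq:g} and \eqref{eq:Lp} give
\[
\|W_{n+m}\|_p\ge\|W_nb[g]\|_p\ge t^{-C}\bigl(\|W_n\|_p-\tfrac12\bigr)\|W_m\|_p .
\]
Since $\|W_n\|_p,\|W_m\|_p\ge1$, the proof is complete.\qed

\section{Proof of the comparison inequalities}\label{sec:comparison}

\subsection{Fractional moments and the logarithm: proof of \eqref{eq:comp1}}

Let $\Omega$ be the finite set of paths that contribute to $Z$. Enumerate the space-time sites that they visit. Let $\Gamma_j\subset\Omega$ be the nonempty set of paths through the $j$-th site, and let $\zeta_j$ be the value of $\log w$ there. For $v\in\R^\Omega$ define
\[
Z^{(j)}(v)=\sum_{S\in\Omega}\exp\Bigl(v(S)+\sum_{i\le j}\zeta_i\one_{\Gamma_i}(S)\Bigr)
\]
and
\[
V_j(v)=\frac1p\log\EE[Z^{(j)}(v)^p],\qquad V_j^0(v)=\EE[\log Z^{(j)}(v)],\qquad V^1(v)=\log\sum_{S}\e^{v(S)} .
\]
Put $\eps=C_1p\le\frac12$, with $C_1$ chosen below. We prove by induction on $j$ that
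\begin{equation}\label{eq:induction}
V_j\bigl((1-\eps)v_0+\eps v_1\bigr)\le(1-\eps)V_j^0(v_0)+\eps V^1(v_1)\qquad\text{for all }v_0,v_1\in\R^\Omega.
\end{equation}
Taking $v_0(S)=v_1(S)=\log\mathbf P_f(S)$ and the last $j$ then gives \eqref{eq:comp1}. For $j=0$, \eqref{eq:induction} is H\"older's inequality.

Assume \eqref{eq:induction} for $j-1$. Write $\Gamma=\Gamma_j$, $\zeta=\zeta_j$ and $v=(1-\eps)v_0+\eps v_1$. Let $\theta$ and $\theta_1$ be the derivatives of $V_j$ at $v$ and of $V^1$ at $v_1$ in the direction $\one_\Gamma$. Both lie in $[0,1]$.

\smallskip
\emph{One-site estimates.} Let $F(y)=V_{j-1}(v+y\one_\Gamma)$, so that $V_j(v)=\frac1p\log\EE[\e^{pF(\zeta)}]$. For some random $A\ge0$ and $B>0$,
\[
F'(y)=\frac{\EE[(A+B\e^y)^{p-1}B\e^y]}{\EE[(A+B\e^y)^p]}\in(0,1].
\]
The logarithmic derivative of the numerator lies in $[p,1]$, and that of the denominator lies in $[0,p]$. Hence $F'$ is nondecreasing and $F'(0)\e^{-y^-}\le F'(y)\le F'(0)\e^{y^+}$. Two nondecreasing functions of $\zeta$ are positively correlated, so
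\[
\theta=\frac{\EE[\e^{pF(\zeta)}F'(\zeta)]}{\EE[\e^{pF(\zeta)}]}\ge\EE[F'(\zeta)]\ge C^{-1}F'(0).
\]
Thus $\Delta=F(\zeta)-F(0)$ satisfies $|\Delta|\le C\theta|\zeta|\e^{\zeta^+}$ and $\Delta^+\le\zeta^+$. Take $p_0$ small enough that $(2+p_0)\bar\beta<2$. Then $\EE[\zeta^2\e^{(2+p)\zeta^+}]\le C\beta^2$, with $C$ unchanged when $p_0$ is later decreased. From $\log\EE[\e^{p\Delta}]\le p\EE[\Delta]+p^2\EE[\Delta^2\e^{p\Delta^+}]$ we obtain
\begin{equation}\label{eq:loss}
V_j(v)\le\EE[F(\zeta)]+Cp\beta^2\theta^2 .
\end{equation}
On the other hand, $\log(1+x)\le x-\frac12(x^-)^2$ and $\EE[((w-1)^-)^2]\ge\beta^2/C$. Therefore
\begin{equation}\label{eq:gain}
\EE[V^1(v_1+\zeta\one_\Gamma)]=V^1(v_1)+\EE[\log(1+\theta_1(w-1))]\le V^1(v_1)-C^{-1}\beta^2\theta_1^2 .
\end{equation}
Apply the induction hypothesis to $v_0+\zeta\one_\Gamma$ and $v_1+\zeta\one_\Gamma$, and average over $\zeta$. With \eqref{eq:loss} and \eqref{eq:gain}, this gives
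\[
V_j(v)\le(1-\eps)V_j^0(v_0)+\eps V^1(v_1)+\beta^2\bigl(Cp\,\theta^2-C^{-1}\eps\,\theta_1^2\bigr).
\]
Choose $C_1=4C^2$. Then \eqref{eq:induction} holds whenever $\theta\le2\theta_1$.

\smallskip
\emph{Reduction to the case $\theta\le2\theta_1$.} Replace $v_1$ by $v_1+y\one_\Gamma$ with $y\ge0$, keeping $v_0$ fixed, and let $\theta(y),\theta_1(y)$ be the corresponding derivatives. The function
\[
H(y)=V_j(v+\eps y\one_\Gamma)-\eps V^1(v_1+y\one_\Gamma)
\]
has derivative $\eps(\theta(y)-\theta_1(y))$. Since $\theta_1(y)\to1$ as $y\to\infty$, there is a first $y_*\ge0$ with $\theta(y_*)\le2\theta_1(y_*)$. The function $H$ is nondecreasing on $[0,y_*]$. By the previous case, $H(0)\le H(y_*)\le(1-\eps)V_j^0(v_0)$, which is \eqref{eq:induction}.\qed

\subsection{The size-biased variance: proof of \eqref{eq:comp2}}

Let $\tEE$ be the expectation for the joint law $\prod_{k\le N}w(k,S_k)\,\mathbf P_f(\dd S)\PP(\dd\omega)$. Under it $Z$ has the law of $\widetilde Z$. Given $S$, the disorder variables are independent, with the original law off the path and the tilted law $w\,\dd\PP$ on it.

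For a site $z=(k,y)$ with $1\le k\le N$, put
\[
\mu_z=\frac{\mathbf E_f\bigl[\prod_{i<k}w(i,S_i)\one_{\{S_k=y\}}\bigr]}{Z_{k-1}(f)},\qquad\Sigma=\sum_z\tEE[\mu_z^2].
\]
By $\log x\le x-1$ and the martingale property of $Z_k(f)$,
\begin{equation}\label{eq:entropy}
\tEE[\log Z]\le\sum_{k=1}^N\tEE\Bigl[\frac{Z_k(f)}{Z_{k-1}(f)}-1\Bigr]=\sigma^2\Sigma\le C\beta^2\Sigma .
\end{equation}

We test $\log Z$ against $M=\sum_z\mu_z(\omega_z-\tEE[\omega_z\,|\,S])$. Since $\mu_z$ depends only on earlier disorder, the terms are centered and orthogonal given $S$. Hence $\tEE[M]=0$ and $\tEE[M^2]\le C\Sigma$.

Write $Z=Z^z(1-\rho_z+\rho_zw_z)$. Here $Z^z$ is the partition function with $w_z$ replaced by $1$, and $\rho_z$ is the probability of visiting $z$ in that model. The derivative of $\log Z$ in $\omega_z$ is at least $\beta\rho_z(w_z\wedge1)$.

Condition on $S$ and on all disorder variables but $\omega_z$. The conditional covariance of $\log Z$ and $\omega_z$ is half the expected product of their increments between two independent copies of $\omega_z$. This product is nonnegative. Restrict both copies to a fixed bounded interval on which $\omega$ is not degenerate. There $w_z\ge C^{-1}$, so the covariance is at least $C^{-1}\beta\rho_z$ under either law of $\omega_z$. Hence
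\[
\tEE[M\log Z]\ge C^{-1}\beta\sum_z\tEE[\mu_z\rho_z].
\]
Integrating out $w_z$, and then all the disorder from time $k$ on, we find
\[
\tEE[\mu_z\rho_z]=\EE[\mu_z\,Z^z\rho_z]=\EE[Z_{k-1}(f)\mu_z^2]=\tEE[\mu_z^2].
\]
The Cauchy--Schwarz inequality gives $\Var[\log\widetilde Z]\ge C^{-1}\beta^2\Sigma$. Together with \eqref{eq:entropy}, this proves \eqref{eq:comp2}.\qed

\section{Proof of Proposition \ref{pr:asymptotics}}\label{sec:asymptotics}

We use the following classical argument of Hyers \cite{Hye41}.

\begin{lemma}\label{le:Hyers}
Suppose that $|x_{n+m}-x_n-x_m|\le A\,t_{n+m}^{\kappa}\log t_{n+m}$ for all $n,m\ge L$, with $\kappa\in\{0,\frac12\}$. Then there is $x\in\R$ with $|x_n-xt_n|\le CA\,t_n^\kappa\log(2t_n)$ for all $n\ge L$.
\end{lemma}

\begin{proof}
By telescoping, $y_n=\lim_k2^{-k}x_{2^kn}$ exists and is within the stated distance of $x_n$. The hypothesis gives $y_{n+m}=y_n+y_m$. Hence $my_n=y_{nm}=ny_m$, and $y_n$ is proportional to $n$.
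\end{proof}

\subsection{Moments}

Let $t=t_n$. H\"older's inequality and \eqref{eq:second} give $\EE[W_n^p]\ge\e^{-C(1-p)t}$ for $p\in[0,1]$. Then \eqref{eq:comp1} with $p=p_0$ gives
\begin{equation}\label{eq:log}
\EE[\log W_n]\ge-Ct .
\end{equation}
Thus $-Ct\min(p,1-p)\le\log\EE[W_n^p]\le0$ on $[0,1]$. The convex functions $p\mapsto t^{-1}\log\EE[W_n^p]$ are therefore $C$-Lipschitz there.

Proposition \ref{pr:factor}, with \eqref{eq:transfer} when $p<1$, shows that $\log\EE[W_n^p]$ is additive up to $C_p\log t_{n+m}$. Indeed the error $(C\e^{-t_{n+m}^2})^p$ is negligible compared with $\e^{-Ct_{n+m}}$ for large $t_{n+m}$, and the claim is trivial for bounded $t_{n+m}$. Lemma \ref{le:Hyers} gives (a) with some constant in place of $\Lambda_\beta(p)$. For fixed $\beta$, compare $\delta_0$ and $\upsilon$ in both directions by Lemma \ref{le:initial} or \eqref{eq:Lp}, with $A=L$. This shows that the constant is $\Lambda_\beta(p)$.

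The Lipschitz bound passes to $\Lambda_\beta$. It also makes the convergence $t^{-1}\log\EE[W_n^p]\to\Lambda_\beta(p)$ uniform in $p\in[0,1]$ and $\beta$.

Since $\EE[Z_N^{1/2}]^2\le\EE[Z_N\wedge1]\,\EE[Z_N+1]$, the bound \eqref{eq:input} gives $\Lambda_\beta(\frac12)\le-c_2/2$. By convexity, $\hh_\beta\in[c_2,C]$. Jensen's inequality and \eqref{eq:comp1}, applied to $Z_N$, give
\[
\frac{\Lambda_\beta(p)}{p(1-C_1p)}\le\ell\,\tf(\beta)\le\frac{\Lambda_\beta(p)}p\qquad(0<p\le p_0).
\]
This is the first half of (b).

\subsection{Central limit theorem}

Let $X_n$ have the law of $\log\widetilde W_n$. For $x\ge0$,
\begin{equation}\label{eq:tails}
\PP(X_n\le-x)\le\e^{-x},\qquad\PP(X_n\ge x)\le\e^{Ct_n-x}.
\end{equation}
Let $d$ be the $L^2$ Wasserstein distance. We claim that, for independent $X_n$ and $X_m'$,
\begin{equation}\label{eq:W2}
d(X_{n+m},X_n+X_m')\le C\log t,\qquad t=t_{n+m}.
\end{equation}

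Let $F_1,F_2$ be the distribution functions of $X_{n+m}-\mathbf e$ and $X_n+X_m'-\mathbf e$. Put $\varrho=C\log t$. By \eqref{eq:cdf} and Proposition \ref{pr:factor}, $F_1(x)\le F_2(x+\varrho)+Ct^{-2}$, and likewise with the indices exchanged. Clip both variables to $[-Ct,Ct]$. This preserves these inequalities and, by \eqref{eq:tails}, costs at most $C$ in $L^2$. For the quantile coupling $(Y_1,Y_2)$ of the clipped variables,
\[
\EE[(Y_2-Y_1-\varrho)^+]=\int\bigl(\PP(Y_1\le x)-\PP(Y_2\le x+\varrho)\bigr)^+\dd x\le C/t ,
\]
and symmetrically. Since $|Y_1-Y_2|\le Ct$, we get $\|(|Y_1-Y_2|-\varrho)^+\|_2\le C$. Removing $\mathbf e$ costs another constant, and \eqref{eq:W2} follows.

\smallskip
\emph{The mean.} By \eqref{eq:W2} and Lemma \ref{le:Hyers}, $|\EE[X_n]-ht_n|\le C\log(2t_n)$ for some $h$. We show that $h=\hh_\beta$. Let $p\le\frac12$ and $t=t_n$. Since $\EE[W_n^{1-p}]=\EE[\e^{-pX_n}]$, Jensen's inequality gives $\Lambda_\beta(1-p)\ge-ph$. Conversely, the upper bound in Proposition \ref{pr:factor} and \eqref{eq:transfer} give
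\[
\log\EE[W_{2n}^{1-p}]\le2\log\EE[W_n^{1-p}]+Cp\log(2t)+C\e^{-t^2}.
\]
By \eqref{eq:tails}, $\log\EE[\e^{-pX_n}]\le-p\EE[X_n]+Cp^2t^2$. Iterating the doubling inequality, we obtain
\[
t\Lambda_\beta(1-p)\le-pht+Cp\log(2t)+Cp^2t^2+C\e^{-t^2}.
\]
Choosing $t$ of order $p^{-1/2}$ gives $\Lambda_\beta(1-p)/p\le-h+Cp^{1/3}$. Hence $h=\hh_\beta$, and (b) is proved.

\smallskip
\emph{The fluctuations.} We use a halving argument in the spirit of \cite{Pit99}. Let $\bar X_n=X_n-\EE[X_n]$. Centering does not increase $d$, and $d^2$ is subadditive over sums of independent centered variables. Halve $n$ successively $j$ times, and assume that $\bar t\coloneqq2^{-j}t_n\ge10$. This produces $2^j$ lengths $n_k\in\{\lfloor2^{-j}n\rfloor,\lceil2^{-j}n\rceil\}$, all at least $L$. With independent summands, \eqref{eq:W2} gives
\begin{equation}\label{eq:halving}
d\Bigl(\bar X_n,\sum_{k\le2^j}\bar X^{(k)}_{n_k}\Bigr)\le C\sum_{i<j}2^{i/2}\log(2^{1-i}t_n)\le C\sqrt{t_n}\,\frac{\log\bar t}{\sqrt{\bar t}} .
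\end{equation}
Taking $\bar t\in[10,20)$ and using \eqref{eq:tails} shows that $v_n\coloneqq\Var[X_n]\le Ct_n$. Then \eqref{eq:W2} gives $|v_{n+m}-v_n-v_m|\le C\sqrt{t_{n+m}}\log t_{n+m}$. By Lemma \ref{le:Hyers} there is $\sd_\beta\in[0,C]$ with
\[
|v_n-\sd_\beta^2t_n|\le C\sqrt{t_n}\log(2t_n).
\]
By \eqref{eq:comp2}, $\sd_\beta^2\ge\hh_\beta/C\ge C^{-1}$.

Now let $t_n\to\infty$, with $\beta$ varying arbitrarily, and keep $\bar t\in[M,2M)$ for a large fixed $M$. By \eqref{eq:tails} the summands in \eqref{eq:halving} have uniformly bounded third moments, so their sum satisfies Lyapunov's central limit theorem. Its variance is $\sd_\beta^2t_n(1+O(M^{-1/2}\log M))$. Letting $M\to\infty$ in \eqref{eq:halving}, we conclude that $(X_n-\hh_\beta t_n)/(\sd_\beta\sqrt{t_n})$ converges in law to a standard Gaussian. With \eqref{eq:cdf} this proves (c).

\subsection{Large deviations}

The upper bound in (d) follows from $x\wedge K\le x^pK^{1-p}$ and the uniform convergence of the moments.

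For the lower bound put $\psi_n(x)=\log T_{W_n}(\e^x)\le0$. This function is nondecreasing and $1$-Lipschitz in $x$. It is nonincreasing in $n$, because $W_n$ is a martingale. Also $\psi_n(0)\ge-Ct_n$, since $\EE[W_n\wedge1]\ge1/(1+\EE[W_n^2])$. We have $T_{W_nW_m'}(K_1K_2)\ge T_{W_n}(K_1)T_{W_m}(K_2)$. So Proposition \ref{pr:factor} gives
\[
\psi_{n+m}(x+y)\ge\psi_n(x)+\psi_m(y)-C_A\log t_{n+m}\qquad(|x|\le At_n,\ |y|\le At_m),
\]
the error $C\e^{-t_{n+m}^2}$ being absorbed as before. Take $n_0$ with $\bar t\coloneqq t_{n_0}\ge2$. Iteration along a balanced binary tree gives
\begin{equation}\label{eq:blocks}
\psi_{kn_0}\Bigl(\sum_{i\le k}x_i\Bigr)\ge\sum_{i\le k}\psi_{n_0}(x_i)-C_Ak\log\bar t\qquad(|x_i|\le A\bar t),
\end{equation}
because $\sum_{j\le\log_2k}2^j\log(2^{1-j}k\bar t)\le Ck\log\bar t$.

Fix $\eps>0$ and let $I(p)=\max_{|x|\le A\bar t}\{\psi_{n_0}(x)-(1-p)x\}$. We claim that if $A$ is large, and then $\bar t$ is large, we have for all $\beta$
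\begin{equation}\label{eq:I}
I(p)\ge\bar t\,(\Lambda_\beta(p)-\eps)\qquad(0\le p\le1).
\end{equation}
By \eqref{eq:second}, \eqref{eq:log} and Markov's inequality, there is a constant $A_0$ such that $\psi_{n_0}(A_0\bar t)\ge-1$ and $\psi_{n_0}(-A_0\bar t)\ge-A_0\bar t-1$. For $A\ge A_0$ this gives $I(p)\ge-1-A_0\bar t\min(p,1-p)$. That proves \eqref{eq:I} when $\min(p,1-p)\le\delta\coloneqq\eps/(2A_0)$. For the other values of $p$, \eqref{eq:mellin} gives
\[
\EE[W_{n_0}^p]\le2A\bar t\,\e^{I(p)}+2\e^{-\delta A\bar t}.
\]
For large $A$ the last term is at most half of the left side, and \eqref{eq:I} follows.

Let $|a|<A$, and let $\hat\psi$ be the concave envelope of $\psi_{n_0}$ on $[-A\bar t,A\bar t]$. It is nondecreasing and $1$-Lipschitz, so it has a supporting line at $a\bar t$ of slope $1-p\in[0,1]$. By \eqref{eq:I},
\[
\hat\psi(a\bar t)=I(p)+(1-p)a\bar t\ge\bar t\,(\Psi_\beta(a)-\eps).
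\]
The point $(a\bar t,\hat\psi(a\bar t))$ is a convex combination of two points of the graph of $\psi_{n_0}$. Take $k=\lceil n/n_0\rceil$, and let the $x_i$ in \eqref{eq:blocks} be their two abscissas, in the corresponding proportions up to rounding. Monotonicity in $n$ and the Lipschitz property give
\[
\psi_n(at_n)\ge k\bar t\,(\Psi_\beta(a)-\eps)-C_Ak\log\bar t-C_A\bar t .
\]
Divide by $t_n$. Then let $t_n\to\infty$, $\bar t\to\infty$ and $\eps\to0$, in this order. This proves (d).\qed

\section{Proof of the main results}\label{sec:main}

\subsection{Directed polymers}

Write $t=t_{N+L}=\tau+O(1)$ and $T=T_{W_{N+L}}=T_{Z_N(\upsilon)}$.

\begin{lemma}\label{le:spread}
Let $R\ge\sqrt\ell$, $\cN=R^2/\ell$, $K>0$ and $t\ge C_A$. Every mass function $f$ supported in $B(0,AR)$ satisfies
\begin{equation}\label{eq:upper}
T_{Z_N(f)}(K)\le T(t^C\cN K)+C\e^{-t^2}.
\end{equation}
If $f$ is $A$-spread on scale $R$, there is a random variable $0\le Y\le Z_N(f)\wedge K$ with
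\begin{equation}\label{eq:Y}
\EE[Y]\ge(1-t^{-1})\,T(t^{-C}K)-C\e^{-t^2},\qquad\Var[Y]\le t^C\,\frac K{\cN}\,\EE[Y].
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{eq:upper} is Lemma \ref{le:initial} with $g=\upsilon$. For \eqref{eq:Y}, keep the cells $B$ with $f(B)\ge1/(t^2\cN)$. At most $CA^2\cN$ cells meet the support of $f$, so the discarded mass is at most $1/t$. On a kept cell, the conditional law $f_B$ satisfies $f_B\le3At^2/L$.

Let $Z_B$ be the part of $Z_N(f_B)$ due to paths that stay within distance $t^2\sqrt L$ of their starting point. Then $\EE[Z_N(f_B)-Z_B]\le C\e^{-t^2}$. Put $Y=\sum_Bf(B)(Z_B\wedge K)$, the sum being over kept cells. The bound on $\EE[Y]$ follows from Lemma \ref{le:initial} for the pair $(\upsilon,f_B)$. Each summand is at most $CAK/\cN$ and is independent of all but $Ct^4$ of the others. This gives the bound on the variance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:polymer}]
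Apply Lemma \ref{le:spread} with $R=r\sqrt N$, so that $\cN=r^2\tau$.

(i) The upper bound follows from \eqref{eq:upper}, Proposition \ref{pr:asymptotics}(d) and the trivial bound $\e^{b\tau}$. For the lower bound let $K_0=\e^{b\tau}$, and take $K=t^{-C}\cN K_0$ so that $\Var[Y]\le K_0\EE[Y]$. By Cauchy--Schwarz,
\[
\EE[Y\wedge K_0]\ge\EE\Bigl[\frac Y{1+Y/K_0}\Bigr]\ge\frac{\EE[Y]^2}{\EE[Y]+\EE[Y^2]/K_0}\ge\frac13\bigl(\EE[Y]\wedge K_0\bigr).
\]
By \eqref{eq:Y} and Proposition \ref{pr:asymptotics}(d), $\EE[Y]\ge\exp(\tau\Psi_\beta(2c+b)-o(\tau))$.

(ii) The functions $\Lambda_\beta$ are equi-Lipschitz on $[0,1]$. Passing to a subsequence, we may assume that they converge uniformly to some $\Lambda_*$. Define $\Psi_*,\mm_*$ accordingly. Since $c>0$, the infimum defining $\mm_\beta(c)$ is attained away from $p=0$, so $\mm_\beta(c)\to\mm_*(c)$. The quantity
\[
J(a)\coloneqq\Psi_*(a)+2c-a=\min_{0\le p\le1}\{\Lambda_*(p)+2c-pa\}
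\]
is negative for $a>\mm_*(c)$ and positive for $a<\mm_*(c)$.

In the first case, Markov's inequality and (i) give $\PP(r^2Z_N(f)\ge\e^{a\tau})\le\e^{\tau J(a)+o(\tau)}\to0$. In the second case take $K=\e^{a\tau}$ in \eqref{eq:Y}. Then $\Var[Y]/\EE[Y]^2\le\e^{-\tau J(a)+o(\tau)}\to0$. So with probability tending to one, $r^2Z_N(f)\ge\frac12r^2\EE[Y]\ge\e^{a\tau}$.

(iii) Let $\pi_*\in[0,1]$ be the value of $\Phi$ in the statement. By Proposition \ref{pr:asymptotics}(c), $T(t^\kappa\cN)=\pi_*+o(1)$ for each fixed $\kappa\in\R$. Taking $K=t^{-C-1}\cN$ in \eqref{eq:Y} gives $\Var[Y]\le1/t$ and $\EE[Y]\ge\pi_*-o(1)$. Hence $\EE[(Z_N(f)\wedge2-\pi_*)^-]\to0$. On the other hand, \eqref{eq:upper} gives $\EE[Z_N(f)\wedge2]\le\pi_*+o(1)$. So $Z_N(f)\wedge2-\pi_*\to0$ in $L^1$, and the claim follows because $\pi_*\le1$.
\end{proof}

\subsection{The limit $\beta\downarrow0$}

\begin{proof}[Proof of Theorems \ref{th:lyap} and \ref{th:universal}]
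By scaling we take $\vt=0$. Fix a large $\tau$, and let $N=\lfloor\tau L\rfloor$ and $f=\cU_{\sqrt\tau}^{(L)}$. For small $\beta$, $f$ is $A$-spread on scale $\sqrt N$ with an absolute constant $A$, and $N/\ell=\tau+O(1)$. Combine Proposition \ref{pr:asymptotics} with Lemma \ref{le:spread} and \eqref{eq:transfer}, or with \eqref{eq:Lp} when $p>1$. For $p\in(0,2)$ and $x\in\R$ we get
\begin{equation}\label{eq:finite}
\bigl|\log\EE[Z_N(f)^p]-\tau\Lambda_\beta(p)\bigr|\le C_p\log\tau,\qquad
\Bigl|T_{Z_N(f)}(\e^x)-\Phi\Bigl(\frac{x-\hh_\beta\tau}{\sd_\beta\sqrt\tau}\Bigr)\Bigr|\le\eps(\tau),
\end{equation}
where $\eps(\tau)\to0$ does not depend on $\beta$ or $x$.

Let $\beta\downarrow0$. By \eqref{eq:CSZ} and \eqref{eq:second}, the moments and truncated means in \eqref{eq:finite} converge to those of $\sZ\coloneqq\sZ^0_\tau(\cU_{\sqrt\tau})$. So any limit point of $(\Lambda_\beta(p),\hh_\beta,\sd_\beta)$ satisfies \eqref{eq:finite} with $\sZ$ in place of $Z_N(f)$, for all large $\tau$. These inequalities determine the limit point uniquely. Hence the limit $(\Lambda(p),\hh,\sd)$ exists and does not depend on the law of $\omega$, and the moment asymptotics in Theorem \ref{th:lyap} hold.

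The stated properties of $\Lambda$ follow from Proposition \ref{pr:asymptotics}. The convergence $\Lambda_\beta\to\Lambda$ is uniform on $[0,1]$. In Proposition \ref{pr:asymptotics}(b), let $\beta\downarrow0$ and then $p\downarrow0$. This gives $\hh=\Lambda'(1-)$ and $\ell_\beta\tf(\beta)\to\Lambda'(0+)=-\ff$, which completes the proof of Theorem \ref{th:universal}.

By Fatou's lemma, $\EE[\log\sZ]\ge\limsup_{\beta\downarrow0}\EE[\log Z_N(f)]$, so $\sZ$ satisfies \eqref{eq:comp1}. Letting $\tau\to\infty$ and then $p\downarrow0$ gives $\liminf\tau^{-1}\EE[\log\sZ]\ge-\ff$. For each $p\in(0,1)$, Jensen's inequality gives
\[
\EE\Bigl[\Bigl(\frac{\log\sZ}\tau-\frac{\Lambda(p)}p\Bigr)^+\Bigr]\le\frac1{p\tau}\log\bigl(1+\EE[\sZ^p]\e^{-\tau\Lambda(p)}\bigr)\longrightarrow0 .
\]
Since $\Lambda(p)/p\to-\ff$, these two facts imply $\tau^{-1}\log\sZ\to-\ff$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:SHE}]
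Changing $\varphi$ by $\eps$ in $L^1(\R^2)$ changes $I_N$ by at most $\eps$ in $L^1(\PP)$. We may therefore assume that $\varphi$ is bounded and compactly supported. Then $I_N$ has the law of $Z_N(f)$ for some $f$ spread on scale $r\sqrt N$, where $\log r=c\tau+O(1)$. Apply Theorem \ref{th:polymer}(iii), and for (i) also Theorem \ref{th:universal}.
\end{proof}

\subsection{The Stochastic Heat Flow}

We first transfer Theorem \ref{th:polymer} to the SHF, again with $\vt=0$. Consider a sequence $\tau_k\to\infty$ and densities $\varphi_k$. Both sides of \eqref{eq:CSZ} are nonnegative with mean one, so the convergence holds in the $L^1$ Wasserstein distance. Choose $\beta_k\downarrow0$ so fast that, with $N_k=\lfloor\tau_kL\rfloor$:
\begin{itemize}
\item the laws of $Z_{N_k}(\varphi_k^{(L)})$ and $\sZ^0_{\tau_k}(\varphi_k)$ are within distance $\e^{-\tau_k^2}$;
\item $|\hh_{\beta_k}-\hh|+|N_k/\ell_{\beta_k}-\tau_k|\le1/\tau_k$.
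\end{itemize}
It follows that (i)--(iii) of Theorem \ref{th:polymer} hold for $\sZ_t^\vt(\varphi_{r\sqrt t})$, with $\Psi,\mm,\hh,\sd$, whenever $\varphi$ is bounded and compactly supported. The upper bound in (i) holds uniformly over $\cM_1(r\sqrt t)$, as one sees by choosing nearly optimal $\varphi_k$.

\begin{proof}[Proof of Theorems \ref{th:mass} and \ref{th:average}]
Theorem \ref{th:mass} is part (ii), because $\sZ_t^\vt(B(0,r\sqrt t))=\pi tr^2\sZ_t^\vt(\cU_{r\sqrt t})$ and $\mm(c)$ has the sign of $c-\tilde c$. Theorem \ref{th:average} is part (iii), extended to all densities by approximation in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rate}]
Part (i) with $b=0$ is \eqref{eq:rate1}. Markov's inequality then gives the upper bound in \eqref{eq:rate2}. For the lower bounds let $Z=\sZ_t^\vt(\cU_{\e^{c\tau}\sqrt t})$.

Suppose first that $c<\hat c$, and let $b>0$. Then $\Psi(2c+b)>\Psi(2c)$, so for large $\tau$
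\[
\e^{b\tau}\,\PP(Z\ge\eps)\ge T_Z(\e^{b\tau})-T_Z(1)\ge\e^{\tau\Psi(2c)} .
\]
Letting $b\downarrow0$ proves \eqref{eq:rate2}. The case $c\ge\hat c$ follows, since the supremum is monotone in $c$ and $\Psi(2c)\to0$ as $c\uparrow\hat c$.

Put $\Lambda^c(p)=\Lambda(p)+2c(1-p)$, and let $\mu$ be the right side of \eqref{eq:rate3}. By \eqref{eq:upper}, \eqref{eq:transfer} and Proposition \ref{pr:asymptotics}(a), we have $\sup_\varphi\EE[\sZ_t^\vt(\varphi)^p]\le\e^{\tau\Lambda^c(p)+o(\tau)}$ for $p\in[\gamma,1]$. Jensen's inequality gives the upper bound in \eqref{eq:rate3}.

For the lower bound use $\EE[Z^\gamma]\ge\e^{(\gamma-1)b\tau}T_Z(\e^{b\tau})$. By part (i), it suffices to find $b\in\R$ such that
\[
\gamma b\ge\mu\qquad\text{and}\qquad\Lambda^c(p)+(\gamma-p)b\ge\mu\quad\text{for all }p\in[0,1].
\]
If the minimum defining $\mu$ is attained at some $p_*>\gamma$, take $b=\mu/\gamma$. The convex function $\Lambda^c(p)-pb$ is nonnegative on $[\gamma,1]$ and vanishes at $p_*$, so it is nonnegative on $[0,1]$. Otherwise $\mu=\Lambda^c(\gamma)$, and we take for $b$ the right derivative of $\Lambda^c$ at $\gamma$. The first condition then follows from minimality, and the second from convexity.
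\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:constants}]
Take Gaussian disorder. By \cite[Theorem 1.2]{LX26}, the function $p\mapsto\log\EE[Z_N^p]/(p(p-1))$ is nondecreasing on $\R\setminus\{0,1\}$. By \cite[Theorem 1.3]{BN26}, $\ell_\beta\lim_NN^{-1}\log\EE[Z_N^2]\to16\,\e^{-\pi-\alpha}=\e^{-\gamma_{\rm E}}$ as $\beta\downarrow0$. Hence $-\Lambda(p)/(p(1-p))$ is nondecreasing on $(0,1)$ and at most $\frac12\e^{-\gamma_{\rm E}}$. Its limits at $0$ and $1$ are $\ff$ and $\hh$. Thus $\ff\le\hh\le\frac12\e^{-\gamma_{\rm E}}$ and $p(1-p)\ff\le-\Lambda(p)\le p(1-p)\hh$. Maximizing over $p$ gives $\ff/8\le\tilde c\le\hh/8=\hat c/4$.
\end{proof}

\end{document}
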